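# Quasi-breathers and the absence of small breather families in the 3+1 dimensional $\phi^4$ model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spherically symmetric, time-periodic solutions of the $\phi^4$ equation in 3+1 dimensions are studied for frequencies $\omega=\sqrt{2(1-\varepsilon^2)}$ near the mass threshold. A continuous family of quasi-breathers is proved to exist for all small $\varepsilon$. Their $1/r$ tails obey an exponentially small bound with the rate predicted by formal asymptotics. It is also proved that, outside a discrete set of frequencies, there is no time-symmetric solution of amplitude $O(\varepsilon)$ and width $O(1/\varepsilon)$ that falls off like a higher power of $1/r$. No Stokes constant is assumed to be non-zero. The proof continues the problem to imaginary $\varepsilon$, where the obstruction becomes a rational number that can be evaluated modulo a prime.

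## I. INTRODUCTION

The spherically symmetric $\phi^4$ equation in three space dimensions,

$$-\phi_{tt}+\Delta\phi=\phi(\phi^2-1),\tag{1}$$

has localized, almost periodic solutions of very long lifetime, called oscillons [2]. Honda and Choptuik [3] conjectured that an exactly periodic localized solution, a breather, lies behind them. Fodor, Forgács, Grandclément and Rácz [1] gave numerical evidence for a different picture. They found a continuous family of *quasi-breathers*, periodic solutions with a core and a small standing-wave tail, and no frequency at which the tail disappears. They asked for an analytical decision on the existence of breathers.

Later work on this model is numerical or formal. The small-amplitude expansion was developed in [4]. In [5] the method of Segur and Kruskal [6] gave a tail with exponential factor $e^{-\sqrt3P/\varepsilon}$, where $P\approx0.602$. Weakly localized periodic solutions in higher dimensions have been constructed rigorously for power nonlinearities, by bifurcation from static solutions [7] and variationally [8]. These constructions do not give exponentially small tails.

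More has been proved in 1+1 dimensions. Lu [9] obtained solutions with exponentially small tails. Gomide, Guardia, Seara and Zeng [10] justified the Segur–Kruskal asymptotics for odd nonlinearities, and excluded small single-bump breathers provided a Stokes constant is non-zero. That condition holds generically, but the $\phi^4$ nonlinearity is not odd about its vacuum. Small breathers that are odd in space were excluded in [11]. Kowalczyk and Martel [12] recently described the limiting shape that small $\phi^4$ breathers would have, leaving their existence open.

This paper treats both questions of [1] near the threshold $\omega=\sqrt2$. It proves that the quasi-breather family exists, and that small breathers can occur at most at a discrete set of frequencies.

For the second result, I show that an accumulation of breather frequencies would force a holomorphic radiation coefficient to vanish identically. Complex scaling [13] continues this coefficient to imaginary $\varepsilon$. There it must be singular, because an explicit rational number is non-zero. Using singularities at complex parameter values to rule out breather families is an idea from the one-dimensional rigidity theorems of Kichenassamy [14] and of Denzler and Birnir, McKean and Weinstein [15]. Denzler also used number theory, for a perturbation of the sine-Gordon equation.

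Section II gives the mode equations and the results. Section III constructs the core and inverts the linearized problem. Quasi-breathers are constructed in Sec. IV, breathers are excluded in Sec. V, and Sec. VI derives the consequences for tails and oscillon lifetimes.

## II. FOURIER DECOMPOSITION NEAR THE THRESHOLD

### A. Equations

The two vacua are equivalent, and I expand about $\phi=1$. Put

$$\omega^2=2(1-\varepsilon^2),\qquad \theta=\omega t,\qquad \rho=\sqrt2\,\varepsilon r,\qquad \phi=1+2\varepsilon u .$$

As in [1], solutions are time-symmetric: $u=\sum_{n\in\mathbb Z}u_n(\rho)e^{in\theta}$ with $u_{-n}=u_n$. The $n$-th mode of an expression is written $[\cdot]_n$. From now on $\Delta$ acts in $\rho$, and $\langle x\rangle=1+|x|$. Equation (1) becomes

$$Lu+\varepsilon f(u)=0,\qquad f(u)=3u^2+2\varepsilon u^3,$$

where $L$ acts on the $n$-th mode as

$$L_n=-\varepsilon^2\Delta-k_n^2,\qquad k_n^2=n^2(1-\varepsilon^2)-1 .$$

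For functions of $\theta$, $|u|$ denotes the Banach algebra norm $\sum\langle n\rangle^m|u_n|$. I use $m=2$ in Sec. IV and $m=0$ in Sec. V. Sections II and III hold for both.

Write $u=2U\cos\theta+\varepsilon V$, where $V$ has no modes $\pm1$. Let $R=(1-\Delta)^{-1}$, and let $G$ be an inverse of $L$ on the modes $n\ne\pm1$, extended by zero on $n=\pm1$. The equations are

$$U=-R\,[12UV\cos\theta+3\varepsilon V^2+2u^3]_1,\qquad V=-Gf(u).\tag{2}$$

At $\varepsilon=0$, $G_n$ becomes $G_n^0=(1-n^2)^{-1}$, and (2) is solved by

$$U^0=S/\sqrt{24},\qquad V^0=(U^0)^2(2\cos2\theta-6),\qquad \Delta S-S+S^3=0 .$$

A *bound state* is a real radial solution $S\not\equiv0$ of the last equation that tends to zero at infinity. The positive one is the *ground state*. I use three known facts.

* The function $\rho e^\rho S$ has a finite non-zero limit. This is standard ODE asymptotics.
* Only finitely many bound states have $|S(0)|$ below a given number [17, Theorem 2].
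* The operator $-\Delta+1-3S^2$ has no radial $L^2$ kernel; equivalently, the variation $\partial S/\partial S(0)$ is unbounded. This is the central step of the uniqueness proofs in [16] for the ground state and in [17] for states with nodes.

Theorem 1 and the Corollary need only the ground state.

### B. Results

Let $P$ be the half-width of the largest strip $|\mathrm{Im}\,\rho|<P$ in which the ground state is holomorphic. It is positive because $S$ is real analytic and extends to a sector (Sec. III A).

**Theorem 1.** *Let $S$ be the ground state and $0<c<\sqrt3P$. For all small $\varepsilon>0$, Eq. (1) has a real, regular, time-symmetric solution of frequency $\omega$. It depends continuously on $\varepsilon$, uniformly on compact sets, and satisfies*

$$\phi=1+\sqrt{2/3}\;\varepsilon\,S(\sqrt2\varepsilon r)\cos\omega t+O\big(\varepsilon^2\langle\varepsilon r\rangle^{-1}\big).$$

*As $r\to\infty$,*

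$$\phi=1+\sum_{n\ge2}A_n\frac{\cos\big(\sqrt{n^2\omega^2-2}\;r\big)}{r}\cos n\omega t+O(r^{-2}),\qquad \sum_{n\ge2}|A_n|\le e^{-c/\varepsilon}.$$

**Theorem 2.** *Let $M>0$ and $\gamma>1$. There are $\varepsilon_0>0$ and a set $\mathcal E\subset(0,\varepsilon_0)$, with no accumulation point except possibly $0$, with the following property. If $\varepsilon\in(0,\varepsilon_0)\setminus\mathcal E$, the only regular real solution $\phi=1+\sum_{n\ge0}\phi_n(r)\cos n\omega t$ of (1) with*

$$\sum_{n\ge 0}|\phi_n(r)|\le M\varepsilon\,\langle\varepsilon r\rangle^{-\gamma}\tag{3}$$

*is $\phi\equiv1$.*

The condition $\gamma>1$ is sharp, since the solutions of Theorem 1 satisfy (3) with $\gamma=1$ for some $M$.

**Corollary.** *(i) Outside a discrete set of $\varepsilon$, the quasi-breather of Theorem 1 has some $A_n\neq0$, and hence infinite energy.*

*(ii) For $0<c<\sqrt3P$ and small $\varepsilon$, Eq. (1) has a solution of energy $(1+o(1))\|S\|_{L^2(\mathbb R^3)}^2/(3\sqrt2\,\varepsilon)$ that equals a quasi-breather for $r+|t|\le e^{2c/\varepsilon}$.*

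### C. The operators

For $n=0$, take $G_0=(1-\varepsilon^2\Delta)^{-1}$. For $|n|\ge2$, put $\kappa_n=k_n/\varepsilon$ and

$$J_n(\rho)=\frac1{\varepsilon^2\kappa_n}\int_\rho^\infty\sin\kappa_n(\rho-\rho')\,\rho'F_n(\rho')\,d\rho' .\tag{4}$$

Then $L_n(J_n/\rho)=F_n$ for $\rho>0$. I remove the singularity at the origin in two ways:

$$G^{\rm c}_nF=\frac{J_n(\rho)-J_n(0)\cos\kappa_n\rho}{\rho},\qquad G^{\rm e}_nF=\frac{J_n(\rho)-J_n(0)e^{-\kappa_n\rho}}{\rho}.$$

The first is an exact inverse, but it produces a tail. The second produces no tail, but it has a defect:

$$L_nG^{\rm e}_nF=F_n+2k_n^2J_n(0)\,e^{-\kappa_n\rho}/\rho .\tag{5}$$

Let $\|F\|_1=\int_0^\infty\rho|F|\,d\rho$. Suppose $\rho h$ vanishes at $0$ and at $\infty$, and $F_n=L_nh$ has $\|F_n\|_1<\infty$. Then $\rho h-J_n$ is a decaying solution of the harmonic oscillator equation, so it is zero. Hence, for both choices,

$$\rho h=J_n,\qquad J_n(0)=0,\qquad G_nL_nh=h.\tag{6}$$

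In particular, for smooth decaying $h$ and $n\ne\pm1$,

$$G_nh=-k_n^{-2}\,(h+\varepsilon^2G_n\Delta h).\tag{7}$$

Apart from the factor $\rho'/(\varepsilon^2\kappa_n)$, the kernels of the two numerators are bounded by $2$, vanish at $\rho=0$, and have Lipschitz constant $2\kappa_n$ in $\rho$. The Yukawa kernel of $G_0$ obeys the same bounds with $\kappa_n$ replaced by $1/\varepsilon$. Together with (5), this gives for $G=G^{\rm c}$ or $G^{\rm e}$

$$\varepsilon(\rho+\varepsilon)|GF|+\varepsilon^2\rho\,|\partial_\rho GF|+\|LGF\|_1\le C\|F\|_1 .\tag{8}$$

## III. THE CORE

### A. Three versions of the core problem

I solve (2) in three Banach algebras $X$ of functions with values in the $\theta$-algebra. In each case $X^2$ denotes the scalar functions $U$ with $U,\nabla U,\Delta U\in X$.

**(a) Strip.** Here $S$ is the ground state, $\varepsilon>0$, $0<P'<P$ and $0<k'<\sqrt3$. The norm is $\sum_{|\alpha|\le3}\int_{\mathbb R^3}e^{P'|\xi|}|\partial^\alpha\hat h|\,d\xi$, which controls $\sup\langle\rho\rangle^3|h|$. For $|n|\ge2$, $G_n$ is the Fourier multiplier $\chi(\varepsilon|\xi|)/(\varepsilon^2|\xi|^2-k_n^2)$. The cutoff $\chi$ is smooth, equals $1$ on $[0,k']$, and has compact support in $[0,\sqrt3)$.

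**(b) Sector.** Here $|\arg\varepsilon|<\delta/4$. The functions are holomorphic in $\Sigma=\{|\arg\rho|<\delta\}$, the norm is $\sup e^{4|\rho|/5}|h|$, and $G=G^{\rm e}$.

**(c) Ray.** Here $\rho=s/\tau$ with $s\ge0$, so that $\Delta=\tau^2\Delta_s$. Put $\mu=\varepsilon\tau$. The parameters range over

$$\Omega=\{0<|\varepsilon|<\varepsilon_0,\ \ |\log|\tau||<\delta,\ \ |\arg\tau|<\delta,\ \ \delta/2<\arg\mu<(\pi-\delta)/2\}.$$

The functions are continuous in $s$, with norm $\sup e^{3s/4}|h|$. We have $L_n=\mu^2(\lambda_n^2-\Delta_s)$ with

$$\lambda_0=1/\mu,\qquad\lambda_{\pm1}=1/\tau,\qquad\lambda_n=ik_n/\mu\quad(|n|\ge2).$$

For small $\varepsilon_0$, all these have positive real part. The operator $G_n$ is convolution with $e^{-\lambda_n|x|}/(4\pi\mu^2|x|)$.

**Lemma 1.** *Let $S$ be a bound state or zero. Take $\delta$ small, and then $\varepsilon_0$ small. In each setting, (2) has a solution within $O(|\varepsilon|+|\tau-1|)$ of $(U^0,V^0)$ in $X^2\times X$, where $\tau=1$ in (a) and (b). It is unique in a fixed ball about $(U^0,V^0)$, whose radius in (c) is independent of $\delta$. It is continuous in $\varepsilon$ in (a), and holomorphic in the parameters in (b) and (c).*

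*Proof.* First, $G$ is bounded on $X$ uniformly in $\varepsilon$. In (a), the multipliers and their derivatives are uniformly bounded. In (c), $|\varepsilon|\,\mathrm{Re}\,\lambda_n$ is bounded below for $n\ne\pm1$. In (b), $G_0$ and $R$ act ray by ray as in (c), and preserve holomorphy.

For $|n|\ge2$ in (b), put $\rho'=\rho+\sigma$ in (4) and split the sine into exponentials. Integrate $e^{\pm i\kappa_n\sigma}$ along $\arg\sigma=\pm\delta$, where it is at most $e^{-c_\delta|\sigma/\varepsilon|}$. For real $\varepsilon$ and $\rho$ this agrees with (4) by Cauchy's theorem. Since $|\rho+\sigma|\ge|\rho|$,

$$|\kappa J|+|J'|\le C|\varepsilon|^{-1}(|\rho|+|\varepsilon|)\,e^{-4|\rho|/5}\|F\|_X .$$

This bounds $G^{\rm e}F$ directly for $|\rho|\ge|\varepsilon|$. For $|\rho|\le|\varepsilon|$, integrate the derivative of the numerator from $0$.

Next, $\|(G_n-G_n^0)h\|_X\le C|\varepsilon|^2\|h\|_{X^2}$ for $n=0,\pm2$. This follows from the symbol in (a), and from (7) in (b) and (c). Also $f(u)=12U^2\cos^2\theta+O(\varepsilon)$. So on bounded subsets of $X^2\times X$, the right side of (2) differs from its limit by $O(|\varepsilon|+|\tau-1|)$ in $C^1$. After $V$ is eliminated, the linearization of the limiting system is $1-3RS^2$.

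It remains to show that $S\in X^2$ and that $1-3RS^2$ is invertible on $X^2$.

In (c), $RS^2$ is compact by the Arzelà–Ascoli theorem, and the kernel of $1-3RS^2$ is trivial. The same holds for any weight $e^{as}$ with $0<a<1$.

For (b), the implicit function theorem therefore gives a holomorphic family $S_\tau=(1-\tau^2\Delta_s)^{-1}S_\tau^3$ for $\tau$ near $1$. For real $\tau$ it equals $S(s/\tau)$, so it depends on $s/\tau$ only. This continues $S$ to $\Sigma$ with the required decay. In the same way, $(1-3RS^2)h=g$ is uniquely solvable on each ray with uniform bounds, and the solutions form a holomorphic function of $s/\tau$.

For (a), decay in $\Sigma$ implies exponential decay on closed substrips of $|\mathrm{Im}\,\rho|<P$. Shifting the contour in the one-dimensional Fourier transform of $\rho S$ gives $S\in X^2$. Convolution with $\widehat{S^2}$ is smoothing and the symbol of $R$ decays, so $RS^2$ is again compact.

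The uniform contraction principle now gives all the assertions. ∎

### B. The linearized problem on the real axis

On the real axis, (8) loses a factor $1/\varepsilon$, so the quadratic coupling is not small. Its second iterate is small, because it connects modes with different wave numbers. Define

$$\|F\|_Y=\sup\rho\langle\rho\rangle^2|F|,\qquad \|v\|_Z=\sup(\rho+\varepsilon)|v|,$$

$$\|h\|_{Y^2}=\sup\langle\rho\rangle^3(|h|+|h'|)+\|\Delta h\|_Y .$$

Then $\|F\|_1\le\|F\|_Y$, and $R:Y\to Y^2$ is bounded. Let $\mathcal Z$ be the space of $z=2z_1\cos\theta+\varepsilon v$ with $(z_1,v)\in Y^2\times Z$ and $v_{\pm1}=0$. Put

$$\mathcal GF=2\varepsilon^{-1}(RF_1)\cos\theta+\varepsilon GF,$$

so that (2) reads $u=-\mathcal Gf(u)$.

**Lemma 2.** *Let $\varepsilon>0$ and $G=G^{\rm c}$ or $G^{\rm e}$. Let $q=12U_*\cos\theta+\varepsilon q_*$ and $q^0=6V^0+24(U^0)^2\cos^2\theta$. If*

$$\eta=\varepsilon+\|U_*-U^0\|_{Y^2}+\|q_*-q^0\|_Y+\varepsilon\sup\langle\rho\rangle^2|q_*|$$

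*is small, and $\mathcal Kz=-\mathcal G(qz)$, then $1-\mathcal K$ has a uniformly bounded inverse on $\mathcal Z$.*

*Proof.* The two components of $\mathcal Kz$ are

$$-R\,[12U_*v\cos\theta+2q_*z_1\cos\theta+\varepsilon q_*v]_1,$$

$$-G\big(24U_*z_1\cos^2\theta+12\varepsilon U_*v\cos\theta+2\varepsilon q_*z_1\cos\theta+\varepsilon^2q_*v\big).$$

By (8), $\varepsilon G:Y\to Z$ is bounded. By (7), $G=G^0+O(\varepsilon)$ on trigonometric polynomials of fixed degree with coefficients in $Y^2$. Hence $\mathcal K=\mathcal K_0+\mathcal N+O(\eta)$, where

$$\mathcal K_0(z_1,v)=\big(-R[12U^0v\cos\theta+2q^0z_1\cos\theta]_1,\ -24\,G^0(U^0z_1\cos^2\theta)\big),$$

$$\mathcal N(z_1,v)=\big(0,\ -12\varepsilon\,G(U^0v\cos\theta)\big).$$

The operator $\mathcal N$ is bounded, and $\mathcal N\mathcal K_0=O(\varepsilon)$ by (7). Eliminating $v$ reduces $1-\mathcal K_0$ to $1-3RS^2$ on $Y^2$, which is invertible as before.

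To estimate $\mathcal N^2$, let $v=GF$. Since the modes $\pm1$ are absent, only the couplings $n\to j=n\pm1$ with $|n|,|j|\ge2$ occur. For these,

$$(k_n^2-k_j^2)\,U^0v_n=L_j(U^0v_n)-U^0L_nv_n+\varepsilon^2\big(2(U^0)'v_n'+v_n\Delta U^0\big),$$

and $|k_n^2-k_j^2|\ge1$. Apply $G_j$ and use (6) and (8). This gives $\|G(U^0v\cos\theta)\|_Z\le C\varepsilon^{-1}\|F\|_1$, so $\mathcal N^2=O(\varepsilon)$.

Thus $1+\mathcal N$ is invertible, and $(1+\mathcal N)(1-\mathcal K)=1-\mathcal K_0+O(\eta)$. ∎

## IV. QUASI-BREATHERS

This section proves Theorem 1. Choose $P'$ and $k'$ with $P'k'>c$, and let $\bar u$ be the solution in setting (a). It satisfies

$$L\bar u+\varepsilon f(\bar u)=\varepsilon e,$$

where $e$ is the part of $f(\bar u)$ removed by $\chi$. Since $\hat e$ is supported in $|\xi|\ge k'/\varepsilon$, we have $\|e\|_Y\le Ce^{-P'k'/\varepsilon}$.

Now take $G=G^{\rm c}$ and $q=f'(\bar u)$, which satisfies the hypothesis of Lemma 2. By (6), $u=\bar u+z$ solves $u=-\mathcal Gf(u)$ if

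$$(1-\mathcal K)z=-\mathcal G\big(e+(3+6\varepsilon\bar u)z^2+2\varepsilon z^3\big).\tag{9}$$

I solve (9) in the space $\mathcal T$ of real continuous functions

$$z=\langle\rho\rangle^{-1}\sum_{|n|\ge2}\alpha_n\cos(\kappa_n\rho)e^{in\theta}+\tilde z,\qquad \|z\|_{\mathcal T}=\sum\langle n\rangle^2|\alpha_n|+\sup\langle\rho\rangle^2|\tilde z| .$$

Call a bound *polynomial* if it is a fixed power of $1/\varepsilon$. For $F\in Y$, (4) gives $|J|\le C\|F\|_Y/(\varepsilon\langle\rho\rangle)$. With (8), this shows that $\mathcal G$ maps $Y$ into both $\mathcal T$ and $\mathcal Z$ with polynomial bounds. Multiplication by $q$ maps both spaces into $Y$. Therefore

$$(1-\mathcal K)^{-1}=1+\mathcal K+\mathcal K(1-\mathcal K)^{-1}\mathcal K$$

is polynomially bounded on $\mathcal T$.

Every product on the right of (9) lies in $Y$, except the product of two tails. That product is a sum of terms

$$\alpha_n\alpha_{n'}\langle\rho\rangle^{-2}e^{i(\pm\kappa_n\pm\kappa_{n'})\rho}e^{ij\theta},\qquad j=n+n',\quad 2\le|n|\le|n'| .$$

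For $|j|\le1$, the operators $R$ and $G_0$ preserve the decay $\langle\rho\rangle^{-2}$. For $|j|\ge2$, I use the absence of three-wave resonances, familiar from normal form theory [18]. We have

$$(k_j\pm k_{n'})^2-k_n^2=2\big(jn'(1-\varepsilon^2)\pm k_jk_{n'}\big)-1 .$$

The right side has modulus at least $1$, because $\sqrt{(1+k_j^2)(1+k_{n'}^2)}\ge1+k_jk_{n'}$. Hence $|k_j\pm k_n\pm k_{n'}|\ge1/(3|n|)$ for all signs.

So (4) converges as an improper integral. One integration by parts gives

$$\kappa_j|J_j|+|J_j'|\le C\,|n|\,|\alpha_n\alpha_{n'}|\,\varepsilon^{-1}\langle\rho\rangle^{-1}.$$

Since $\langle j\rangle^2|n|\le4\langle n\rangle^2\langle n'\rangle^2$, these terms can be summed. Thus $(z,z')\mapsto\mathcal G(zz')$ is polynomially bounded on $\mathcal T$.

It follows that (9) is a contraction on a ball of radius $\varepsilon^K$, for a large fixed $K$. Its solution satisfies

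$$\|z\|_{\mathcal T}\le \varepsilon^{-K}e^{-P'k'/\varepsilon}.\tag{10}$$

The functions $u$ and $u_{\theta\theta}$ are continuous, and by the equation so is $\Delta u$. Thus the solution is regular. Lemma 1 and (10) give both expansions in Theorem 1.

For continuity, let $\varepsilon_i\to\varepsilon>0$. The modes of the corresponding $z$ are equicontinuous, and the sums and integrals in (9) converge uniformly. Any limit point therefore solves (9) in the same ball, and uniqueness gives convergence. ∎

## V. BREATHERS

### A. Reduction to the zeros of a holomorphic function

**Lemma 3.** *Consider solutions satisfying (3) along a sequence $\varepsilon\to0$. Then $|V|\le C\langle\rho\rangle^{-3}$. Along a subsequence, $(U,V)\to(U^0,V^0)$ in $Y^2\times Y$, where $S$ is a bound state or zero.*

*Proof.* We may assume $\gamma\le3$. Put $w=\langle\rho\rangle^{-\gamma}$. Since $|f(u)|\le Cw^2$, the equations for the modes $0$ and $1$ give $|V_0|\le Cw^2$ and $|\Delta U|\le Cw/\varepsilon$. The interior gradient estimate on balls of radius $\sqrt\varepsilon$ gives $|U'|^2\le Cw^2/\varepsilon$.

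The function

$$h=V-V_0-2U^2\cos2\theta-2\varepsilon U^3\cos3\theta$$

contains only modes $|n|\ge2$. On these modes,

$$f(u-\varepsilon h)=6U^2\cos2\theta+16\varepsilon U^3\cos3\theta+O(\varepsilon^2w^2).$$

Therefore

$$|Lh|\le C\varepsilon w|h|+C\varepsilon^2\big(w^2+|\Delta (U^2)|+|\Delta (U^3)|\big).\tag{11}$$

Because $\gamma>1$, (6) applies to $h$ and gives

$$\rho|h|\le C\varepsilon^{-1}\int_\rho^\infty\rho'|Lh|\,d\rho' .$$

The last bracket in (11) is $O(w^2/\varepsilon)$, and $w$ is integrable. Gronwall's inequality yields $\rho|h|\le C\langle\rho\rangle^{2-2\gamma}$. It follows that

$$(1-\Delta)U=-[3V(u+2U\cos\theta)+2u^3]_1=O\big(\rho^{-1}\langle\rho\rangle^{2-3\gamma}\big).$$

So (3) holds with $\min(2\gamma-1,3)$ in place of $\gamma$, and a larger constant. After finitely many repetitions $\gamma=3$, and $U$ is bounded in $Y^2$.

The last bracket in (11) is now $O(\rho^{-1}\langle\rho\rangle^{-5})$. The same argument gives $\rho|h|\le C\varepsilon\langle\rho\rangle^{-4}$ and $\|Lh\|_1\le C\varepsilon^2$. By (8), $h$ is also bounded, which proves the bound on $V$.

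By (7), $V_0=-6U^2+O(\varepsilon)$ in $Y$. Hence $U=24R(U^3)+O(\varepsilon)$ in $Y^2$. The map $U\mapsto U^3$ is compact from $Y^2$ to $Y$, so a subsequence converges. ∎

For given $M$, only finitely many $S$ can occur. So for small $\varepsilon$, every solution $u$ satisfying (3) is close to the limit belonging to one of them. Let $\tilde u$ be the sector solution (b) for this $S$.

By (6), $u$ solves (2) with $G=G^{\rm e}$, as does $\tilde u$. Their difference satisfies $z=\mathcal Kz$ with

$$q=3(u+\tilde u)+2\varepsilon(u^2+u\tilde u+\tilde u^2).$$

Lemma 2 gives $u=\tilde u$. If $S=0$, then $u=0$. Otherwise, (6) shows that all the defects

$$\Lambda_n(\varepsilon)=J_n(0)\quad\text{for }F=f(\tilde u),\qquad |n|\ge2,$$

vanish. They are holomorphic for $0<|\varepsilon|<\varepsilon_0$, $|\arg\varepsilon|<\delta/4$. Theorem 2 therefore follows, after decreasing $\varepsilon_0$, from the next statement.

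**Proposition.** *For each bound state $S$, some $\Lambda_n$ is not identically zero.*

The rest of this section proves the Proposition.

### B. The radiation coefficient

Let $u$ be the ray solution (c), and put $y=\varepsilon su$. Then

$$(\mu^2\partial_s^2+k_n^2)\,y_n=[3y^2/s+2y^3/s^2]_n .\tag{12}$$

The modes $0$ and $\pm1$ generate a formal solution

$$T(A,B)=\sum_{a+b+j\ge1}A^{a+b}B^j\,e^{i(a-b)\theta-\nu s/\mu}\,h_{abj}(s),\qquad\nu=(a+b)\varepsilon+j,\tag{13}$$

with $a,b,j\ge0$ and $h_{100}=h_{010}=h_{001}=1$. For degree $d=a+b+j\ge2$, Eq. (12) requires

$$(\mu^2\partial_s^2+k_{a-b}^2)\big(e^{-\nu s/\mu}h_{abj}\big)=e^{-\nu s/\mu}g_{abj},$$

where $g_{abj}$ is a polynomial in $1/s$ and the coefficients of lower degree.

To solve this recursion, let $\mathcal H_0=\mathbb C$. For $i\ge1$, let $\mathcal H_i$ consist of the functions

$$h(s)=\int_0^\infty e^{-\sigma s}\sigma^{i-1}\varphi(\sigma)\,d\sigma,$$

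with $\varphi$ bounded and continuous, normed by $\sup|\varphi|$. Such an $h$ is holomorphic and $O((\mathrm{Re}\,s)^{-i})$ for $\mathrm{Re}\,s>0$, and $s^ih$ has a limit as $s\to+\infty$. Also $1/s\in\mathcal H_1$ and $\mathcal H_i\mathcal H_{i'}\subset\mathcal H_{i+i'}$.

Define $h_{abj}$ by dividing the density $\varphi$ of $g_{abj}$ by

$$Q(\sigma)=(\nu+\mu\sigma)^2+k_n^2,\qquad n=a-b .$$

As long as no $Q$ vanishes on $[0,\infty)$, this gives $g_{abj},h_{abj}\in\mathcal H_{d-1}$, holomorphic in the parameters.

That condition holds on the connected set $\Omega_+=\Omega\cap\{0<\arg\varepsilon<\pi/2\}$:

* For $n=0$, the imaginary part of $\nu+\mu\sigma=\pm1$ forces $a=b=\sigma=0$, and then $d=1$.
* For $|n|=1$ and $d\ge2$, we have $\mathrm{Re}(\nu+\mu\sigma)>\mathrm{Re}\,\varepsilon$.
* For $|n|\ge2$, we have $|\mathrm{Im}\,k_n|=n^2\,\mathrm{Re}\,\varepsilon\;\mathrm{Im}\,\varepsilon/\mathrm{Re}\,k_n<|n|\,\mathrm{Re}\,\varepsilon\le\mathrm{Re}(\nu+\mu\sigma)$.

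From now on, $T$ is truncated to the finitely many terms with $\mathrm{Re}(\nu/\mu)\le\mathrm{Re}\,\lambda_2$.

**Lemma 4.** *At each point of $\Omega_+$ there are $A,B,D$ and $\Gamma>\mathrm{Re}\,\lambda_2$ such that*

$$y=T(A,B)+2De^{-\lambda_2s}\cos2\theta+O(e^{-\Gamma s}).\tag{14}$$

*The coefficients $A$ and $D$ are unique and holomorphic on $\Omega_+$. Moreover, $A=\lim_{s\to\infty}e^{s/\tau}y_1$ is holomorphic and non-zero on all of $\Omega$.*

*Proof.* Fix a point, and use its truncation in a small neighbourhood. Choose $\Gamma>\mathrm{Re}\,\lambda_2$ below the decay rates of all omitted terms and below $\mathrm{Re}\,\lambda_n$ for $|n|\ge3$. Then $T$ solves (12) on $s\ge1$ up to $O(e^{-\Gamma s})$.

Suppose $y-T(A,B)=O(e^{-\beta s})$ with $A,B$ holomorphic. This is true for $A=B=0$ and $\beta=2/3$. Choose $\beta'$ different from all $\mathrm{Re}\,\lambda_n$, with $\beta<\beta'\le\min(\beta+2/3,\Gamma)$.

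Both $y$ and $T$ are $O(e^{-2s/3})$. So the operator on the left of (12) maps $y-T$ to $O(e^{-\beta's})$. Variation of constants gives

$$y-T=\sum_{\beta\le\mathrm{Re}\,\lambda_n<\beta'}C_ne^{in\theta-\lambda_ns}+O(e^{-\beta's}),$$

with $C_n=C_{-n}$ holomorphic. If $C_1$ or $C_0$ occurs, add it to $A$ or $B$ respectively. This removes the term and changes the rest of $T$ by $O(e^{-(\beta+2/3)s})$. Finitely many steps, of which only the last crosses $\mathrm{Re}\,\lambda_2$, give (14) with holomorphic coefficients.

The leading term of $y_1$ determines $A$. If $\mathrm{Re}\,\lambda_0\le\mathrm{Re}\,\lambda_2$, the mode $0$ of (14) then determines $B$. Otherwise $B$ does not appear in the truncation. In either case $D$ is unique, so its local definitions agree.

Finally, let $F$ be the bracket in the first equation of (2). The kernel of $R$ gives

$$A/\varepsilon=-\tau^{-1}\int_0^\infty\sinh(s/\tau)\,sF\,ds,\qquad F=O(e^{-3s/2}).$$

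For small $\delta$ and $\varepsilon_0$, this is close to $\lim\rho e^\rho U^0\ne0$ throughout $\Omega$. ∎

**Lemma 5.** *If all $\Lambda_n$ vanish identically, then $D\equiv0$ on $\Omega_+$.*

*Proof.* Take $0<\arg\varepsilon<\delta/4$ and $\delta/2<\arg\tau<\delta$. By (5), $\tilde u$ is an exact solution in $\Sigma$. Its restriction to $\rho=s/\tau$ is bounded and decaying, so it solves (2) in setting (c). For small $\delta$ it lies in the uniqueness ball of Lemma 1, and is therefore the ray solution.

With $s=\tau\rho$ we have $\lambda_2s=i\kappa_2\rho$. Consider $e^{i\kappa_2\rho}[y-T]_2$ in the region $|\rho|\ge1$, $-\arg\tau\le\arg\rho\le3\delta/4$. Both $y$ and $T$ are holomorphic and bounded there, so this function has exponential type.

It tends to $D$ along the lower edge by (14). It tends to $0$ along the upper edge, where $e^{i\kappa_2\rho}$ decays. By the Phragmén–Lindelöf principle it is bounded, and then the two limits are equal [19]. So $D=0$ on an open subset of $\Omega_+$, and hence on all of it. ∎

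### C. A resonance at imaginary $\varepsilon$

Let $c_{ab}$ and $N_{ab}$ be the limits of $s^{a+b-1}h_{ab0}$ and $s^{a+b-1}g_{ab0}$ as $s\to\infty$. Introduce the formal series $W=\sum c_{ab}\xi^a\eta^b$, with $c_{00}=0$ and $c_{10}=c_{01}=1$. The recursion of Sec. V B gives, for $a+b\ge2$,

$$Q_{ab}\,c_{ab}=N_{ab}=[\xi^a\eta^b]\,(3W^2+2W^3),\qquad Q_{ab}=(a-b)^2-1+4ab\,\varepsilon^2 .\tag{15}$$

Here $[\xi^a\eta^b]$ extracts a coefficient. For a prime $p>7$, put

$$\varepsilon_p=\frac i2\sqrt{\frac3{p(p-2)}},\qquad l=2p-2 .$$

At $\varepsilon=\varepsilon_p$ we have $l\varepsilon=ik_2$.

For $2\le a+b\le l$, the number $Q_{ab}(\varepsilon_p)$ vanishes only if $\{a,b\}=\{p,p-2\}$. Indeed, it is negative for $|a-b|\le1$. For $|a-b|\ge2$ we have $ab\le p(p-2)$, with equality only for that pair. Thus $N_{p,p-2}(\varepsilon_p)$ is a well-defined rational number.

**Lemma 6.** *The denominator of $N_{p,p-2}(\varepsilon_p)$ is prime to $p$, and*

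$$N_{p,p-2}(\varepsilon_p)\equiv-2\pmod p .$$

*In particular, this number is not zero.*

*Proof.* Put $b_*=p-2$ and discard powers of $\eta$ above $b_*$. Let $K=\eta/(1-\eta)$ and $\vartheta=\eta\,\partial_\eta$. Then

$$\vartheta K=K+K^2,\qquad \vartheta^2K=K+3K^2+2K^3 .$$

The second identity shows that $c_{0b}=1$ for $b\ge1$. By symmetry, $c_{a0}=1$ for $a\ge1$.

For $1\le a\le p-1$ and $1\le b\le b_*$, the number $Q_{ab}$ has $p$-adic valuation $-1$. By induction in (15), these $c_{ab}$ are $\equiv0\pmod p$. So the part $W_<$ of $W$ with $a<p$ satisfies

$$W_<\equiv K+\xi+\xi^2+\dots+\xi^{p-1}.$$

Let $H=\sum_{b<b_*}c_{pb}\eta^b$ and $E=[\xi^p](3W_<^2+2W_<^3)$. The series $E$ has $p$-integral coefficients, and

$$E\equiv(3+6K)(p-1)+(p-1)(p-2)\equiv-(1+6K).$$

The coefficient of $\xi^p$ in (15) is the exact identity

$$\sum_{b<b_*}Q_{pb}\,c_{pb}\eta^b+N_{pb_*}\eta^{b_*}=6(K+K^2)H+E,\tag{16}$$

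in which

$$Q_{pb}=(b_*-b)(b_*-b+\beta),\qquad\beta=\frac{4p-5}{p-2}.$$

To eliminate $H$, use the adjoint solution

$$\Psi=1+\frac{6K}{1+\beta}+\frac{12K^2}{(1+\beta)(2+\beta)},\qquad\vartheta(\vartheta+\beta)\Psi=6(K+K^2)\Psi .$$

The differential equation follows directly from $\vartheta K=K+K^2$. Multiply (16) by $\Psi$ and take the coefficient of $\eta^{b_*}$. The sum on the left contributes $[\eta^{b_*}]\,H\,\vartheta(\vartheta+\beta)\Psi$, which cancels the $H$ term on the right. Hence

$$N_{pb_*}=[\eta^{b_*}](E\Psi).$$

Now $\beta\equiv5/2$, so for $p>7$ we have $\Psi\equiv1+\frac{12}7K+\frac{16}{21}K^2$. Then

$$-E\Psi\equiv1+\tfrac{54}7K+\tfrac{232}{21}K^2+\tfrac{32}7K^3 .$$

The coefficients $[\eta^{b_*}]K^i=\binom{p-3}{i-1}$ are congruent to $1,-3,6$ for $i=1,2,3$. Therefore

$$-N_{pb_*}\equiv\frac{54-232+192}{7}=2 .\qquad∎$$

### D. Proof of the Proposition

Suppose all $\Lambda_n\equiv0$, so that $D\equiv0$ by Lemma 5. Choose a prime $p>7$ with $|\varepsilon_p|<\varepsilon_0$, and fix $\tau=e^{-3i\delta/4}$. The point $(\varepsilon_p,\tau)$ lies on the boundary of $\Omega_+$ but inside $\Omega$. So $y$ is holomorphic in $\varepsilon$ near it.

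Put

$$\zeta=\frac l\tau-\lambda_2=\frac{l\varepsilon-ik_2}{\mu}.$$

At $\varepsilon_p$ we have $\zeta=0$ and $d\zeta/d\varepsilon=(l-4/l)/\mu$. Thus $\zeta$ is a local coordinate. Since $\mathrm{Re}\,\mu>0$, small real $\zeta>0$ correspond to points of $\Omega_+$.

At $\varepsilon_p$, the terms retained in (13) have $a+b\le l$. For $n=0$, $Q(\sigma)\ne0$ by the same argument as before. For $n\ne0$, the number $ik_n$ is imaginary, so $Q(\sigma)=0$ forces $j=\sigma=0$.

By Sec. V C, all retained terms are therefore holomorphic near $\varepsilon_p$, except those with indices $(p,p-2,0)$ and $(p-2,p,0)$. These two do not enter the sources of other retained terms. Their common source $g=g_{p,p-2,0}\in\mathcal H_{l-1}$ is holomorphic near $\zeta=0$.

In these two terms, replace $e^{-ls/\tau}h(s)$ by another solution of the same equation,

$$y_*(s)=-\frac1{2\lambda_2\mu^2}\int_1^\infty e^{-\lambda_2|s-s'|}\,e^{-ls'/\tau}g(s',\zeta)\,ds' .$$

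It is holomorphic near $\zeta=0$. For any fixed rate below $\mathrm{Re}\,\lambda_2$, it decays at that rate when $\zeta$ is small. The proof of Lemma 4, with $\Gamma$ close to $\mathrm{Re}\,\lambda_2$, now applies in a full neighbourhood of $\zeta=0$. It gives (14) for the modified $T$, with a holomorphic coefficient $\tilde D$.

For $\zeta>0$,

$$y_*=-\frac{I(\zeta)}{2\lambda_2\mu^2}\,e^{-\lambda_2s}+O\big(e^{-(\mathrm{Re}\,\lambda_2+\zeta)s}\big),\qquad I(\zeta)=\int_1^\infty e^{-\zeta s}g(s,\zeta)\,ds .$$

By the uniqueness of $D$,

$$0=D=\tilde D-\frac{A^l\,I(\zeta)}{2\lambda_2\mu^2}.$$

Since $A\ne0$, the function $I$ extends holomorphically to $\zeta=0$.

On the other hand, $|\partial_\zeta^ig|\le C_is^{1-l}$ for every $i$, and $s^{l-1}g(s,0)\to N_{p,p-2}(\varepsilon_p)$. Differentiate $I$ exactly $l-1$ times. The terms in which a derivative falls on $g$ are $O(\log(1/\zeta))$. Hence, as $\zeta\downarrow0$,

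$$I^{(l-1)}(\zeta)=\frac{(-1)^{l-1}N_{p,p-2}(\varepsilon_p)+o(1)}{\zeta}.$$

By Lemma 6 this is unbounded, a contradiction. The Proposition and Theorem 2 follow. ∎

## VI. TAILS AND OSCILLON LIFETIMES

For part (i) of the Corollary, suppose all $A_n$ vanish. By (10), the quasi-breather then satisfies (3) with $\gamma=2$ and a constant $M$ independent of $\varepsilon$. Its limiting profile is the ground state, so Sec. V confines $\varepsilon$ to a discrete set. If some $A_n\neq0$, the time average of $\int(\phi-1)^2r^2dr$ diverges, and the energy is infinite.

For part (ii), I cut off the tail, as was done numerically in [1] and in one dimension in [10]. Apply Theorem 1 with some $c'\in(c,\sqrt3P)$. Multiply the Cauchy data of $\phi-1$ by a smooth cutoff equal to $1$ for $r\le e^{2c/\varepsilon}$ and to $0$ for $r\ge2e^{2c/\varepsilon}$.

The core $\bar u$ contributes the stated energy. By (10), $\rho z$ and its first two $\theta$-derivatives are $O(e^{-c'/\varepsilon})$. The field equation and interpolation give the same bound for $(\rho z)'$. So the energy of the truncated tail is at most a power of $1/\varepsilon$ times $e^{-2(c'-c)/\varepsilon}$, which tends to zero.

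The truncated data have a global solution [20]. By finite propagation speed, it equals the quasi-breather for $r+|t|\le e^{2c/\varepsilon}$. ∎

## VII. CONCLUSION

Near the mass threshold, the continuous family of quasi-breathers observed in [1] exists, and its tails are bounded with the exponential rate predicted in [5]. Truncating these solutions gives finite-energy oscillons that remain exactly periodic in their core for an exponentially long time. Small localized breathers satisfying (3) are absent for all but a discrete set of frequencies, so they form no continuous family with varying frequency.

These results have limits. They concern radial, time-symmetric solutions of small amplitude, and $\varepsilon_0$ is not explicit, so they need not cover the frequency range computed in [1]. The tail estimate is an upper bound only. I have also not shown that $\mathcal E$ is empty. The asymptotics of [5, 6] suggest that it is empty for small $\varepsilon_0$, but Lemma 6 does not imply that the Stokes constant appearing there is non-zero.
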